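\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\g}{\mathsf g}
\newcommand{\f}{\mathsf f}
\newcommand{\kk}{\mathsf k}
\newcommand{\cd}{\mathsf c_d}
\newcommand{\F}{\mathsf F}
\newcommand{\K}{\mathsf K}
\newcommand{\LL}{\mathsf L}
\newcommand{\rr}{\mathsf r}
\newcommand{\En}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Fl}{Fluct}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Local laws for Coulomb gases without a minimal lengthscale}
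\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Armstrong and Serfaty bounded the exponential moments of the local energy of a Coulomb gas in dimension $d\ge2$, in bulk cubes larger than a length $\rho_\beta$ which diverges at high temperature. This length has been conjectured to be the threshold for such bounds. We show that there is no threshold. The local laws hold down to the interparticle distance, uniformly in the temperature and the number of particles, and on arbitrary sets. The only requirement on the background is an upper bound on the mass of small balls, with a logarithmic moment in the plane. The energy bound has the optimal dependence on temperature and volume, and the range of exponential moments is optimal up to the endpoint. The proof uses maximum principles for partition functions in place of screening and of the bootstrap on scales.
\end{abstract}

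\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the problem}
Let $\g(x)=-\log|x|$ if $d=2$ and $\g(x)=|x|^{2-d}$ if $d\ge3$, so that $-\Delta\g=\cd\delta_0$. The Coulomb gas of $N$ particles in a potential $V$ at inverse temperature $\beta$ has density proportional to
\[
\exp\Big(-\beta N^{\frac2d-1}\Big(\sum_{i<j}\g(x_i-x_j)+N\sum_iV(x_i)\Big)\Big).
\]
We identify a configuration $X$ with the measure $\sum_i\delta_{x_i}$, and write $\la\nu,\nu'\ra=\iint\g(x-y)\,d\nu(x)\,d\nu'(y)$. After a dilation by $N^{1/d}$, which makes the interparticle distance of order one, the law of the gas is exactly
\begin{equation}\label{gibbs}
d\PP(X)\propto e^{-\beta\F(X,\mu)}\,d\mu^{\otimes N}(X),\qquad
\F(X,\mu):=\sum_{i<j}\g(x_i-x_j)-\la X,\mu\ra+\tfrac12\la\mu,\mu\ra ,
\end{equation}
where $\mu$ is the dilated thermal equilibrium measure, of mass $N$; see \cite[Section 2.1]{AS}. We take \eqref{gibbs}, for a general measure $\mu$ of mass $N$, as the definition of the model. Set
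\[
\lambda:=\max(1,\beta^{-1/2}),\qquad \chi(\beta):=1+\1_{d=2}\max(-\log\beta,0).
\]
For small $\beta$, $\lambda$ is the Debye length.

A \emph{local law} says that the energy contained in a small region is at most proportional to its volume. The main theorem of Armstrong and Serfaty \cite[Theorem 1]{AS} is the bound
\begin{equation}\label{ASlaw}
\big|\log\E\exp\big(\tfrac\beta2\F^{\Box_R}\big)\big|\le C\beta\chi(\beta)R^d
\end{equation}
for the energy $\F^{\Box_R}$ in a cube of side $R$, together with its consequences for discrepancies, linear statistics and minimal distances. It is proved for
\[
R\ge\rho_\beta:=C\max\Big(1,\ \beta^{-\frac12}\chi(\beta)^{\frac12},\ \beta^{\frac1{d-2}-1}\1_{d\ge5}\Big).
\]
The cube must also lie in a set where $\mu$ is bounded above and below, at distance at least $N^{1/(d+2)}$ from the boundary of that set. In \cite{AS} the scale $\rho_\beta$ is expected to be optimal, apart from its last term and possibly the logarithm. In the discussion of \cite[(8.0.1)]{Ser24}, where the minimal scale is identified with the Debye length, it is conjectured that the local laws do not hold below it.

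The first local laws, in the plane and at mesoscopic scales, are due to Lebl\'e \cite{Leb17} and to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}. Peilen and Serfaty \cite{PS} extended the method of \cite{AS} to Riesz gases, again above a temperature-dependent scale. Below the Debye length, the closest results are those of Thoma. Building on his overcrowding and separation estimates \cite{Tho24}, he bounded particle numbers and correlation functions from above at the microscale, at high temperature as well, for $C^2$ potentials \cite{Tho25}. Such bounds do not control the local energy, which includes the field of all the distant particles. Asymptotics of planar correlation functions are obtained in \cite{PPT} for $N^{-1}\ll\beta\ll N^{-1/2}/\log N$.

The present paper improves \cite[Theorem 1]{AS} in the following ways.
\begin{itemize}
\item The minimal scale $\rho_\beta$ is replaced by $1$, in every dimension and at every temperature.
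\item Cubes are replaced by arbitrary sets, with a bound proportional to the number of unit cells needed to cover them.
\item The coefficient $\frac12$ in \eqref{ASlaw} is replaced by any number less than $1$.
\item The background may vanish or be singular, and the position of the set is unrestricted.
\end{itemize}

\subsection{Statement of main results}
Throughout, $\mu$ is a positive measure of integer mass $N\ge1$ such that, for some $s\in(d-2,d]$ and $\Lambda>0$,
\begin{equation}\label{H}\tag{H}
\mu(B(x,t))\le\Lambda t^s\qquad\text{for all }x\in\R^d,\ 0<t\le1.
\end{equation}
If $d=2$ we also assume $\int\log(2+|x|)\,d\mu<\infty$, so that \eqref{gibbs} makes sense. No constant depends on this integral.

Let $\eta_0$ be the uniform probability measure on $\partial B(0,\frac14)$. We define the truncated potential and the energy of close pairs by
\[
u_{1/4}:=\g*(\eta_0*X-\mu),\qquad \kk:=\g-\g*\eta_0*\eta_0,\qquad \K(Y):=\sum_{i<j}\kk(y_i-y_j).
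\]
The kernel $\kk$ is nonnegative and vanishes for $|x|\ge\frac12$. The energy in a bounded Borel set $A$ is
\[
\En(A):=\frac1{2\cd}\int_A|\nabla u_{1/4}|^2+\K(X\cap A).
\]
It dominates the energy used in \cite{AS}. Indeed, we check in Appendix~\ref{app} that
\begin{equation}\label{compare}
-CX(\Box_R)\le\F^{\Box_R}\le\En(\Box_R).
\end{equation}
A \emph{cell} is a cube $n+[0,1)^d$ with $n\in\Z^d$, and $\hat A$ is the union of the cells at distance at most $1$ from $A$. We write $\Fl(\varphi):=\int\varphi\,d(X-\mu)$.

\begin{theo}[Local laws]\label{th1}
Let $d\ge2$, assume \eqref{H}, and let $0<\tau<1$. There is a constant $C$, depending only on $d,s,\Lambda$ and $\tau$, such that the following statements hold for all $N\ge1$ and $\beta>0$, and for every cube $\Box_R\subset\R^d$ of side $R\ge1$.
\begin{enumerate}
\item (Energy) For every bounded Borel set $A\subset\R^d$,
\begin{equation}\label{main}
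\log\E\exp\big(\tau\beta\,\En(A)\big)\le C\beta\chi(\beta)\,|\hat A|.
\end{equation}
In particular, \eqref{ASlaw} holds.
\item (Discrepancy) The discrepancy $D:=X(\Box_R)-\mu(\Box_R)$ satisfies
\begin{align}
\log\E\exp\Big(\frac{\beta D^2}{CR^{d-1}}\Big)&\le C\beta\chi(\beta)R^{d-1},\label{disc1}\\
\log\E\exp\Big(\frac{\beta D^2}{CR^{d-2}}\min\Big(1,\frac{|D|}{R^d}\Big)\Big)&\le C\beta\chi(\beta)R^d.\label{disc2}
\end{align}
\item (Linear statistics) For every $1$-Lipschitz function $\varphi$ supported in $\Box_R$,
\begin{equation}\label{lin}
\log\E\exp\Big(\frac{\beta\Fl(\varphi)^2}{CR^d}\Big)\le C\beta\chi(\beta)R^d.
\end{equation}
\item (Minimal distance) With $\rr_i:=\min(\min_{j\ne i}|x_i-x_j|,\frac14)$, almost surely
\begin{equation}\label{mindist}
\log\E\big[e^{\beta\g(\rr_i)}\,\big|\,x_i\big]\le C\beta.
\end{equation}
\end{enumerate}
\end{theo}

\begin{theo}[Optimality]\label{th2}
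Assume \eqref{H}. Let $A$ be a nonempty finite union of cells, and suppose that $d\mu\ge m\,dx$ on the $\lambda$-neighborhood of $A$, where $m>0$. Then
\begin{equation}\label{lower}
\E\,\En(A)\ge c\,\chi(\beta)|\hat A|,
\end{equation}
with $c>0$ depending only on $d,s,\Lambda,m$. By Jensen's inequality, the two sides of \eqref{main} are therefore comparable. Moreover, the left side of \eqref{main} is infinite if $(\tau-1)\beta(N-1)>4$.
\end{theo}

\subsubsection*{Comments on the assumptions}
Condition \eqref{H} holds with $s=d$ if $\mu$ has a bounded density. We require it on all of $\R^d$. In \cite[Theorem 1]{AS} the upper bound is stated on the bulk, and $\|\mu\|_{L^\infty}$ enters the proof through \cite[Lemma B.2]{AS}. The undilated thermal equilibrium measure solves $\Delta\log\mu_\theta=\theta(\cd\mu_\theta-\Delta V)$ with $\theta=\beta N^{2/d}$. For a confining $C^2$ potential, the maximum principle thus gives $\mu_\theta\le\sup\Delta V/\cd$ at every temperature. Exponents $s<d$ allow measures carried by hypersurfaces or fractals, such as a line in the plane.

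\subsubsection*{Comments on the results}
By Jensen's inequality, \eqref{disc1} implies
\[
\log\E\exp\big(C^{-1}\beta R^{2(1-d)}\rho^{d-1}D^2\big)\le C\beta\chi(\beta)\rho^{d-1}\qquad(1\le\rho\le R).
\]
The choice $\rho=\rho_\beta$ contains the first discrepancy estimate of \cite{AS}. The energy bound also goes beyond \cite{AS} at fixed $\beta$. For instance, any $n$ prescribed cells, however they are placed, all have energy at least $T$ with probability at most $\exp(-\beta(\tau T-C\chi(\beta))n)$.

We do not decide the endpoint $\tau=1$. The optimality statement concerns the energy only. For regular backgrounds, finer information on the typical size of fluctuations is available in \cite{Ser23,Leb21,LR}, and we do not improve on it.

\subsubsection*{The role of the Debye length}
The conjecture in \cite{Ser24} rests on the expectation that the gas looks like a Poisson process below the scale $\lambda$. Theorem~\ref{th1} is consistent with that picture. Poisson fluctuations at the scales between $1$ and $\lambda$ create a field whose variance is of order
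\[
\int_{1\le|x|\le2\lambda}|\nabla\g|^2\asymp\chi(\beta),
\]
which is exactly what \eqref{ASlaw} allows. Thus the Debye length may mark the onset of rigidity, but it is not a threshold for the local laws.

\subsection{Method of proof}
We first compare partition functions with different backgrounds and different sets of pinned particles. The cost of adding a charge has to be $O(\beta)$; a cost $O(1)$ would be too large at high temperature. To release a pinned particle, we spread it over a sublevel set of the mean potential. To remove an extra unit of background, we move it to the place where the partition function is largest. A maximum principle produces a particle there, and the two charges cancel. In the plane an isolated piece of background can carry a net charge, and a weight is needed to account for this. The weight cancels for dipoles, which is all that we need.

These comparisons give a Gaussian bound, with an almost sharp constant, on the Laplace transform of the field. We linearize the energy with an auxiliary Gaussian vector. Talagrand's transport inequality \cite{Tal} splits that vector into a shift, which the Gaussian bound controls, and a typical part with independent coordinates. Below the Debye length, the typical part acts as a bounded tilt of the gas. A tilted gas is again of the form \eqref{gibbs}, so it remains only to bound the variance of the field at one point, uniformly over all backgrounds.

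Several ingredients are borrowed. Moving a charge and using superharmonicity is an idea of Lieb; see \cite{Lew}. Thoma \cite{Tho24,Tho25} developed it at positive temperature and proved a maximum principle for correlation functions, which is the closest antecedent of Section~\ref{sec3}. Weighted suprema of correlation functions and Mayer expansions are classical \cite{Rue}, and so are Onsager's smearing of charges \cite{Ons} and the Hubbard--Stratonovich linearization. Recentering a tilted gas at its own equilibrium measure is as in \cite{Joh,Ser23}.

\subsection{Outline of the paper}
Section~\ref{sec2} contains definitions and two elementary lemmas. Section~\ref{sec3} compares partition functions, and Section~\ref{sec4} deduces the Gaussian bound. Section~\ref{sec5} treats the scales below the Debye length. Theorems~\ref{th1} and~\ref{th2} are proved in Sections~\ref{sec6} and~\ref{sec7}.

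\section{Additional definitions and preliminary results}\label{sec2}

\subsection{Notation and a reduction}
Constants $C,c>0$ depend on $d,s,\Lambda$ and on any parameters indicated, but never on $\beta$ or $N$. We abbreviate $\chi=\chi(\beta)$, take balls to be closed, and write $\EE$ for expectation over auxiliary randomness.

By Newton's theorem, a radial probability measure $\alpha$ on $B(0,t)$ satisfies
\begin{equation}\label{newton}
0\le\g-\g*\alpha\le(\g-\g(t))_+,\qquad|\nabla(\g-\g*\alpha)|\le C|x|^{1-d}\1_{|x|\le t}.
\end{equation}
We set $\f:=\g-\g*\eta_0=(\g-\g(\frac14))_+$, so that $\f\le\kk$. By \eqref{H}, the integral $\int_{B(x,t)}(1+|\g(x-\cdot)|)\,d\mu$ is bounded uniformly in $x$ for each $t$. Also, $\g*\nu$ is continuous whenever $\nu$ has compact support and $|\nu|$ is bounded by a multiple of $\mu$. Cutting each cell into cubes of diameter at most $\frac18$, in which every pair has $\kk\ge c$, we see that for every configuration $Y$ and every finite union of cells $A$,
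\begin{equation}\label{count}
\sum_{\text{cells }Q\subset A}Y(Q)^2\le C\big(\K(Y)+|A|\big).
\end{equation}

Neutral measures have nonnegative Coulomb energy. Hence, if $X$ has $n$ points and $b$ is a positive measure of mass $n$ satisfying a bound like \eqref{H}, then \eqref{newton} and $\la\eta_0*X-b,\eta_0*X-b\ra\ge0$ give
\begin{equation}\label{stab}
\F(X,b)\ge-n\big(\tfrac12\g(\tfrac14)+\sup\f*b\big).
\end{equation}

\emph{We may and do assume that $\mu$ has compact support.} Indeed, let $\mu_n$ be the restriction of $\mu$ to $B(0,n)$, normalized to have mass $N$. For large $n$ it satisfies \eqref{H} with constant $2\Lambda$. By \eqref{stab}, the densities with respect to $\mu^{\otimes N}$ of the corresponding Gibbs measures converge pointwise and boundedly to that of $\PP$. Moreover $\nabla\g*(\mu_n-\mu)\to0$ in $L^2_{\rm loc}$. So Theorem~\ref{th1} passes to the limit by Fatou's lemma, and \eqref{lower} does so by the uniform integrability which \eqref{main} provides.

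\subsection{Partition functions}
Let $b$ be a signed measure of integer mass $n$ which differs from $\mu$ by a bounded, compactly supported function. For a tuple $Y$ of $l\le n$ points of $\R^d$, let
\[
Z_b(Y):=\frac1{(n-l)!}\int e^{-\beta\F(Y\cup X,b)}\,d\mu^{\otimes(n-l)}(X),\qquad Z_b:=Z_b(\varnothing).
\]
We set $Z_b(Y)=0$ if $l>n$. We call the points of $Y$ \emph{pinned} and those of $X$ \emph{free}. The free points are integrated against $\mu$, whatever $b$ is. When $Z_b(Y)>0$, the integrand defines a probability measure on the free points, under which the mean of $X$ is
\begin{equation}\label{intensity}
d\rho(z)=\frac{Z_b(Y,z)}{Z_b(Y)}\,d\mu(z).
\end{equation}

\subsection{Sublevel sets and bounded tilts}

\begin{lem}\label{sublevel}
Let $\omega$ be a compactly supported signed measure with $\omega(\R^d)\le0$, such that $H=\g*\omega$ is continuous from $\R^d$ to $(-\infty,+\infty]$. Then $\omega(\{H<T\})\le0$ for every $T\in\R$.
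\end{lem}

\begin{proof}
Let $\phi$ be smooth and nonincreasing, with $\phi=1$ on $(-\infty,T-\ep]$ and $\phi=0$ on $[T,\infty]$. For mollifications $H_\delta$ and $\omega_\delta$, and for large $t$,
\[
\cd\int\phi(H_\delta)\,d\omega_\delta=\int_{B(0,t)}\phi'(H_\delta)|\nabla H_\delta|^2-\int_{\partial B(0,t)}\phi(H_\delta)\,\partial_\nu H_\delta .
\]
Since $\omega(\R^d)\le0$, we have $\partial_\nu H_\delta\ge-O(t^{-d})$. Letting $t\to\infty$ shows that the left side is nonpositive. As $\delta\to0$, $\phi(H_\delta)\to\phi(H)$ locally uniformly, so $\int\phi(H)\,d\omega\le0$. Now let $\ep\to0$.
\end{proof}

For a Borel function $\varphi$ with $|\varphi|\le1$, let $\PP_\varphi$ be the probability measure proportional to $e^{\Fl(\varphi)}\PP$, with expectation $\E_\varphi$. Define
\begin{equation}\label{defM}
\mathcal M(\varphi):=\max_f\Big\{\int\big(\varphi(f-1)-f\log f\big)\,d\mu-\frac\beta2\big\la(f-1)\mu,(f-1)\mu\big\ra\Big\},
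\end{equation}
where $e^{-3}\le f\le e^3$ and $\int f\,d\mu=N$. The functional is strictly concave and continuous on this closed, bounded, convex subset of $L^2(\mu)$. It therefore has a unique maximizer $f_\varphi$.

\begin{lem}\label{tilt}
We have $f_\varphi\le e^2$, and $\PP_\varphi$ is the Gibbs measure \eqref{gibbs} associated with $f_\varphi\mu$. Moreover, $\mathcal M(\varphi)\le\int\varphi^2\,d\mu$ and
\begin{equation}\label{interp}
\log\E e^{\Fl(\varphi)}=\mathcal M(\varphi)+\int_0^1\E_{t\varphi}\Big[\int\varphi\,d(X-f_{t\varphi}\mu)\Big]dt .
\end{equation}
\end{lem}

\begin{proof}
Let $f=f_\varphi$. The optimality condition says that $\log f$ is the truncation to $[-3,3]$ of $\varphi-v$, where $v=\beta\g*((f-1)\mu)+\text{const}$. On $\{v<-1\}$ we have $f>1$, so this set is $\mu$-null by Lemma~\ref{sublevel}. The same argument for $-v$ shows that $\{v>1\}$ is $\mu$-null. Hence $f=e^{\varphi-v}\le e^2$ almost everywhere. The description of $\PP_\varphi$ follows from
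\[
\beta\F(X,\mu)=\beta\F(X,f\mu)+\sum_iv(x_i)+\text{const}.
\]
The inequality $\varphi f-f\log f+f\le e^\varphi$ gives $\mathcal M(\varphi)\le\int(e^\varphi-1-\varphi)\,d\mu\le\int\varphi^2\,d\mu$. Finally, $t\mapsto\mathcal M(t\varphi)$ is convex, vanishes at $0$, and has $\int\varphi(f_{t\varphi}-1)\,d\mu$ as a subgradient. Comparing with the derivative of $\log\E e^{t\Fl(\varphi)}$ gives \eqref{interp}.
\end{proof}

\section{Comparison of partition functions}\label{sec3}

If $d=2$, define
\[
\LL(x,y):=\log(1+|x-y|),\qquad
w(y):=\inf_{\ell>0}\Big\{2\beta\log(1+\ell)+\log\Big(1+\frac2{\mu(B(y,\ell))}\Big)\Big\}.
\]
If $d\ge3$, set $\LL=0$ and $w=0$. In both cases $\LL$ satisfies the triangle inequality, and
\begin{equation}\label{wprop}
|w(x)-w(y)|\le2\beta\LL(x,y),\qquad\int_Qe^w\,d\mu\le Ce^{C\beta}\quad\text{for every cell }Q.
\end{equation}
For the second bound in the plane, take $\ell=\sqrt2$.

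\subsection{Adding a particle}

\begin{lem}\label{insert}
There is a constant $C_0$ such that, for all $Y$ and $y$,
\[
Z_\mu(Y,y)\le e^{C_0\beta+w_Y(y)}Z_\mu(Y),\qquad w_Y(y):=\min\Big(w(y),\ \min_{y'\in Y}2\beta\LL(y,y')\Big).
\]
\end{lem}

\begin{proof}
We may assume that $Y$ consists of fewer than $N$ distinct points. The function $e^{-w_Y}Z_\mu(Y,\cdot)$ is bounded, by \eqref{stab}. It is enough to prove the estimate at a point $y$ where this function is at least $e^{-\beta}$ times its supremum.

\smallskip\noindent\textbf{Step 1: the mean potential.}
Let $\E^y$ denote expectation over the free points $X$ of $Z_\mu(Y,y)$, and let $\rho=\E^yX$. By \eqref{intensity}, $\rho$ is bounded by a multiple of $\mu$. Put
\[
v:=\g*(Y+X-\mu),\qquad h(z):=\E^y[v(z)-v(y)].
\]
Thus $h=\g*(Y+\rho-\mu)+\text{const}$ and $h(y)=0$. Jensen's inequality gives $Z_\mu(Y,z)\ge e^{-\beta h(z)}Z_\mu(Y,y)$. By the choice of $y$ and \eqref{wprop}, we get $h\ge-3$ on $B(y,1)$. By \eqref{newton}, the average of $h$ over this ball is at most $C$. Hence $h\le C$ on a subset occupying at least half of the ball. Let $\alpha$ be the uniform probability measure on that subset. Then $\g*\alpha\le C$.

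Let $O$ be a Borel set with $\mu(O)>0$. In the integral defining $Z_\mu(Y)$, keep only the configurations with a free point in $O$, and single out one such point uniformly at random. This gives
\begin{equation}\label{release}
\frac{Z_\mu(Y)}{Z_\mu(Y,y)}\ge\int_O\E^y\Big[\frac{e^{-\beta(v(z)-v(y))}}{1+X(O)}\Big]d\mu(z)
\ge\frac{\mu(O)}{1+\rho(O)}\exp\Big(-\frac\beta{\mu(O)}\int_Oh\,d\mu\Big),
\end{equation}
where we used the convexity of $(a,t)\mapsto e^{-a}/(1+t)$.

\smallskip\noindent\textbf{Step 2: the case $d\ge3$.}
Take $O=\{h+\g*\alpha<T\}$, with a constant $T$ so large that $\alpha(O)=1$. The measure $Y+\rho+\alpha-\mu$ is neutral, so Lemma~\ref{sublevel} gives $1+\rho(O)\le\mu(O)$. Since $h\le T$ on $O$, the result follows from \eqref{release}.

\smallskip\noindent\textbf{Step 3: the case $d=2$.}
Let $\nu$ be a positive measure of mass $m\in(0,1]$ on $B(y,\ell)$, to be chosen below. Take
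\[
O=\{h+\g*(m\alpha-\nu)<T+\log(1+\ell)\}.
\]
Since $-\g*\nu\le\log(1+\ell)$ on $B(y,1)$, a large constant $T$ again gives $\alpha(O)=1$. We have $-\g*\alpha(z)\le\LL(z,y)$ and $\g(z-z')\le\g_+(z-z')+\log2-\LL(z,z')$. These bounds and Lemma~\ref{sublevel} yield
\begin{equation}\label{planar}
h\le C+2\log(1+\ell)+\g_+*\nu\quad\text{on }O,\qquad m+(Y+\rho-\nu)(O)\le\mu(O).
\end{equation}

First take $\nu=\delta_{y'}$ with $y'\in Y$ and $\ell=|y-y'|$. This atom cancels an atom of $Y$, so Lemma~\ref{sublevel} does apply. We obtain $\mu(O)\ge1+\rho(O)\ge1$. In particular, the $\mu$-average of $\g_+*\nu$ over $O$ is bounded. So \eqref{release} gives $Z_\mu(Y,y)\le e^{C\beta+2\beta\LL(y,y')}Z_\mu(Y)$.

Next take any $\ell$ with $M:=\mu(B(y,\ell))>0$, and set $m=\min(1,M)$ and $\nu=\frac mM\1_{B(y,\ell)}\mu$. Then $\g_+*\nu\le C$, and \eqref{planar} gives $m+\rho(O)\le(1+\frac mM)\mu(O)$. Therefore
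\[
\frac{1+\rho(O)}{\mu(O)}\le\frac1m+\frac1M\le1+\frac2M .
\]
Inserting this in \eqref{release} and optimizing over $\ell$ gives $Z_\mu(Y,y)\le e^{C\beta+w(y)}Z_\mu(Y)$.
\end{proof}

For a tuple $Y$ of $l$ points, define
\[
W(Y):=C_0\beta l+\min\Big\{w(y_1)+\sum_{i=2}^l\min\big(w(y_i),2\beta\LL(y_i,y_{i-1})\big)\Big\},
\]
where the outer minimum is over the orderings of $Y$, and set $W(\varnothing)=0$. Iterating Lemma~\ref{insert} gives
\begin{equation}\label{ruelle}
Z_\mu(Y)\le e^{W(Y)}Z_\mu .
\end{equation}
Directly from the definition,
\begin{equation}\label{Wprop}
W(Y,y)\le W(Y)+w(y)+C_0\beta,\qquad|W(Y,y)-W(Y,y')|\le4\beta\LL(y,y').
\end{equation}

\subsection{Adding dipoles}
Fix $r\in(0,\frac18]$. Let $\kappa_x$ be the uniform probability measure on $B(x,r)$, and set $\kappa=\kappa_0$ and $\g_\kappa=\g*\kappa$.

\begin{prop}\label{dipoles}
Let $x_1,\dots,x_k,y_1,\dots,y_k\in\R^d$ and $b_k=\mu+\sum_{i\le k}\kappa_{x_i}$. Tile $\R^d$ by cubes $q$ of side $r$, and let $n_q$ be the number of $x_i$ in $q$. Then, for every $Y$,
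\[
\log\frac{Z_{b_k}(Y,y_1,\dots,y_k)}{Z_\mu}\le W(Y)+\beta\sum_{i=1}^k\big(C_r+12\LL(x_i,y_i)\big)+C\beta r^{2-d}\sum_qn_q^2,
\]
where $C$ does not depend on $r$.
\end{prop}

\begin{proof}
\textbf{Step 1: a cost function.}
For $z\in\R^d$ let
\[
\nu_z:=\big(e^{w(z)-4\beta\LL(z,\cdot)}-1\big)_+\,\mu .
\]
This measure has mass at most $4$. To see this we may assume that $d=2$ and $w=w(z)>0$. By the definition of $w$, the ball $\{4\beta\LL(z,\cdot)\le t\}$ has $\mu$-measure at most $2/(e^{w-t/2}-1)$ for $0<t\le w$. Hence
\[
\nu_z(\R^d)\le\int_0^w\frac{2e^{w-t}}{e^{w-t/2}-1}\,dt\le\frac2{1-e^{-w/2}}\int_0^we^{-t/2}\,dt=4.
\]
Set $V_z:=\g_\kappa*(8\delta_z-\nu_z)$ and $p(x,z):=c_r+V_z(z)-V_z(x)$. Since $|\g_\kappa(x-y)+\LL(x,y)|\le C_r$, we can fix $c_r$ so large that $4\LL\le p\le12\LL+C_r$ and
\begin{equation}\label{shortlink}
p(x,z')+3\le p(x,z)+p(z,z')\qquad\text{whenever }|x-z|\le1.
\end{equation}
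The \emph{cost} of a chain $y=z_0,z_1,\dots,z_n=x$, with $n\ge1$, is $\sum_jp(z_j,z_{j-1})$. Let $P(x,y)$ be the infimum of these costs. Then
\begin{equation}\label{Pprop}
4\LL\le P\le12\LL+C_r,\qquad P(x,y)\le P(x,z)+P(z,y).
\end{equation}

Define
\begin{equation}\label{score}
S_k:=\sup_{Y,y_1,\dots,y_k}\Big\{\log Z_{b_k}(Y,y_1,\dots,y_k)-W(Y)-\beta\sum_{i=1}^kP(x_i,y_i)\Big\}.
\end{equation}
By \eqref{ruelle}, $S_0\le\log Z_\mu$. We shall prove that
\begin{equation}\label{induct}
S_k\le S_{k-1}+C_r\beta+C\beta r^2\|b_{k-1}-\mu\|_{L^\infty}.
\end{equation}
This implies the proposition. Indeed, label the $x_i$ in rounds, taking in the $n$th round the $n$th point of each cube $q$ with $n_q\ge n$. During that round the added density is at most $Cnr^{-d}$. It remains to sum \eqref{induct} and use \eqref{Pprop}.

Write $b=b_{k-1}$, and call the expression in braces in \eqref{score} the \emph{score}. Let $S\ge S_k$ be its supremum when $x=x_k$ is also allowed to vary. It is finite by \eqref{stab}.

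\smallskip\noindent\textbf{Step 2: the maximum principle.}
Choose $x,Y,y_1,\dots,y_k$ and a chain from $y_k$ to $x$ such that the score exceeds $S-\beta$, even when $P(x,y_k)$ is replaced by the cost $\mathfrak c$ of this chain. Let $z$ be the node preceding $x$ in the chain, and let $\bar Y=(Y,y_1,\dots,y_k)$. As a function of $x$ alone, this modified score equals, up to constants,
\begin{align*}
T(x)&:=\log Z_{b+\kappa_x}(\bar Y)+\beta V_z(x)\\
&=\text{const}+\log\int e^{\beta\g_\kappa*(\bar Y+X+8\delta_z-b-\nu_z)(x)}\,e^{-\beta\F(\bar Y\cup X,b)}\,d\mu^{\otimes(N-|Y|)}(X).
\end{align*}
The measure in the exponent has total mass at least $5$, and its support is bounded uniformly in $X$. As $|x|\to\infty$, the exponent therefore tends uniformly to $-\infty$ if $d=2$, and to $0$ through positive values if $d\ge3$. In both cases the maximizers of the continuous function $T$ form a nonempty compact set.

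Move $x$ to a maximizer farthest from the origin, and update $\mathfrak c$ accordingly. The modified score still exceeds $S-\beta$, and now $\kappa*T(x)<T(x)$. Let $\rho$ be the mean of the free points of $Z_{b+\kappa_x}(\bar Y)$, and put $\omega=\bar Y+\rho+8\delta_z-b-\nu_z$. By Jensen's inequality,
\[
T(x')-T(x)\ge\beta\big(\g_\kappa*\omega(x')-\g_\kappa*\omega(x)\big).
\]
Averaging over $x'\in B(x,r)$, we find $(\g_\kappa-\kappa*\g_\kappa)*\omega(x)>0$. The kernel here is nonnegative and supported in $B(0,2r)$. So the positive part of $\omega$ charges the ball $B:=B(x,2r)$.

If $z\in B$, then the chain has a single link and $z=y_k$. Otherwise we could delete $z$, and by \eqref{shortlink} the score would exceed $S$. Since $b\ge\mu$, we conclude from \eqref{intensity} that either a point of $\bar Y$ lies in $B$, or there is $y\in B$ with
\begin{equation}\label{gain}
Z_{b+\kappa_x}(\bar Y,y)\ge e^{w(z)-4\beta\LL(z,y)}Z_{b+\kappa_x}(\bar Y).
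\end{equation}

\smallskip\noindent\textbf{Step 3: changing partners.}
We claim that there is a choice of the variables with $y_k\in B$ and score at least $S-C_r\beta$. Note that $P(x,y)$ and $P(y,x)$ are at most $C_r$ for $y\in B$. If $y_k\in B$ already, there is nothing to prove. Three cases remain.
\begin{itemize}
\item Suppose that $y_i\in B$ for some $i<k$. Exchange $y_i$ and $y_k$. The claim follows from $P(x_i,y_k)\le P(x_i,y_i)+C_r+\mathfrak c$.
\item Suppose that some $y\in Y$ lies in $B$. Exchange $y$ and $y_k$. By \eqref{Wprop}, $W$ increases by at most $4\beta\LL(y,y_k)\le\beta(\mathfrak c+C)$.
\item Suppose that \eqref{gain} holds. Append $y_k$ to $Y$, and let $y$ be the new $y_k$. Then $\log Z$ increases by at least $w(z)-4\beta\LL(z,y)$, while $W$ increases by at most $w(z)+2\beta\LL(z,y_k)+C_0\beta$. The net loss is at most $\beta(\mathfrak c+C)$, because $\mathfrak c\ge4\LL(x,z)+4\LL(z,y_k)$.
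\end{itemize}
In each case the old cost $\mathfrak c$ is replaced by a cost at most $C_r$. This proves the claim.

\smallskip\noindent\textbf{Step 4: cancelling the two charges.}
Take the variables given by Step 3, and write $y=y_k$ and $Y'=(Y,y_1,\dots,y_{k-1})$. Let $\E'$ denote expectation over the free points $X$ of $Z_b(Y')$, and let $v=\g*(Y'+X-b)$. For $|y'-x|\le1$, expanding the energy gives
\begin{equation}\label{expand}
\log\frac{Z_{b+\kappa_x}(Y',y')}{Z_b(Y')}=\log\E'e^{\beta(\kappa*v(x)-v(y'))}+O(C_r\beta).
\end{equation}
Since $B(x,r)\subset B(y,3r)$, the uniform probability measure on the larger ball equals $t\kappa_x+(1-t)\pi$, where $t=3^{-d}$ and $\pi$ is a probability measure. By \eqref{newton}, the average of $v$ over that ball is at most $v(y)+e_0$, with $e_0:=C+Cr^2\|b-\mu\|_{L^\infty}$. Consequently
\[
\kappa*v(x)-v(y)\le e_0+(1-t)\int\big(\kappa*v(x)-v(y')\big)\,d\pi(y').
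\]
Jensen's inequality and \eqref{expand} now give
\begin{multline*}
\log Z_{b+\kappa_x}(Y',y)\le\beta(e_0+C_r)+t\log Z_b(Y')\\
+(1-t)\sup_{y'\in B(y,3r)}\log Z_{b+\kappa_x}(Y',y').
\end{multline*}
Subtracting $W(Y)+\beta\sum_{i<k}P(x_i,y_i)$ from both sides, we get
\[
S\le\beta(e_0+C_r)+tS_{k-1}+(1-t)S.
\]
Since $S$ is finite and $S_k\le S$, this proves \eqref{induct}.
\end{proof}

\section{A Gaussian bound for the potential}\label{sec4}

From now on, $u:=\g*(X-\mu)$ and $\eta:=\eta_0*\kappa$.

\begin{prop}\label{gauss}
Let $\sigma=\sum_j\sigma_j$ be a finite sum of bounded functions, each of integral zero and supported in a ball of radius $L\ge1$. Let $\bar\sigma=\sum_j|\sigma_j|$. For every finite union of cells $A$, possibly empty, and every $\tau\in(0,1)$,
\begin{multline*}
\frac1\beta\log\E\exp\Big(\beta\int(\eta*u)\,\sigma+\tau\beta\K(X\cap A)\Big)\\
\le\tfrac12\la\sigma,\sigma\ra+Cr^2\|\bar\sigma\|_{L^2}^2+C_r(1+\1_{d=2}\log L)\|\bar\sigma\|_{L^1}+C_\tau|A|,
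\end{multline*}
where $C$ does not depend on $r$.
\end{prop}

\begin{proof}
Denote by $e(\sigma)$ the sum of the two terms involving $\bar\sigma$, with suitable constants.

\smallskip\noindent\textbf{Step 1: from dipoles to densities.}
Let $Y$ have $l\le N$ points, and set $b_Y:=\mu+\eta*\sigma-\eta*\eta*Y$. We claim that
\begin{equation}\label{frac}
\log Z_{b_Y}\le\log Z_\mu+W(Y)+C\beta l+\beta e(\sigma).
\end{equation}
Put $\tilde\sigma_j=\eta_0*\sigma_j$ and, omitting zero terms, $\gamma=\sum_j(\tilde\sigma_j)_+\otimes(\tilde\sigma_j)_-/\int(\tilde\sigma_j)_+$. This measure is carried by pairs at distance at most $2L+1$. Its marginals satisfy $\gamma_1-\gamma_2=\eta_0*\sigma$ and $\gamma_1\le\eta_0*\bar\sigma$. Let $(x_i,z_i)_{i\le k}$ be a Poisson process of intensity $\gamma$, and set
\[
\hat b:=\mu+\sum_{i\le k}(\kappa_{x_i}-\kappa_{z_i})-\eta*\eta*Y .
\]
Then $\hat b$ has mass $N-l$ and mean $b_Y$. Since $\F$ is quadratic in the background,
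\[
\EE\,\F(X,\hat b)-\F(X,b_Y)=\tfrac12\int\la\kappa_x-\kappa_z,\kappa_x-\kappa_z\ra\,d\gamma(x,z)\le\int(C_r+\LL)\,d\gamma .
\]

Next, replace each of the $k+l$ probability measures $\alpha$ which are subtracted in $\hat b$ by an independent pinned point of law $\alpha$. Call these points $y_1,\dots,y_k$ and $Y'$. On average, this removes from the energy the terms $\frac12\la\alpha,\alpha\ra$, each of which is at least $-C$. H\"older's inequality, in the form $\log\int e^{\EE G}\le\EE\log\int e^G$, thus gives
\[
\log Z_{b_Y}\le\EE\log Z_{b_k}(Y',y_1,\dots,y_k)+C\beta l+\beta\int(C_r+\LL)\,d\gamma .
\]
Now apply Proposition~\ref{dipoles}. We have $W(Y')\le W(Y)+C\beta l$ by \eqref{Wprop}, and
\[
\EE\sum_qn_q^2=\sum_q\big(\gamma_1(q)^2+\gamma_1(q)\big)\le r^d\|\bar\sigma\|_{L^2}^2+\|\bar\sigma\|_{L^1}.
\]
This proves \eqref{frac}.

\smallskip\noindent\textbf{Step 2: completing the square.}
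Split a configuration as $X=Y\cup X'$, where $Y$ has $l$ points. Let $\omega=X'-\mu$ and $\varsigma=\sigma-\eta*Y$. By \eqref{newton},
\[
\F(X,\mu)-\K(Y)\ge\F(X',\mu)+\la\eta*Y,\eta*\omega\ra+\tfrac12\la\eta*Y,\eta*Y\ra-Cl .
\]
Since $\int(\eta*u)\sigma=\la\sigma,\eta*\omega\ra+\la\sigma,\eta*Y\ra$, it follows that
\begin{align}
\int(\eta*u)\sigma+\K(Y)-\F(X,\mu)
&\le\tfrac12\la\sigma,\sigma\ra+Cl-\F(X',\mu)+\la\eta*\varsigma,\omega\ra-\tfrac12\la\varsigma,\varsigma\ra\notag\\
&\le\tfrac12\la\sigma,\sigma\ra+Cl-\F(X',b_Y).\label{square}
\end{align}
In the last line we used $\la\varsigma,\varsigma\ra\ge\la\eta*\varsigma,\eta*\varsigma\ra$. This holds because the compactly supported kernel $\g-\g*\eta*\eta$ has Fourier transform $\cd(1-\hat\eta^2)/|\xi|^2\ge0$.

\smallskip\noindent\textbf{Step 3: close pairs.}
Expanding the product over pairs gives
\[
e^{\tau\beta\K(X\cap A)}=\sum_{Y\subset X\cap A}\Psi(Y),\qquad\Psi(Y):=\sum_G\prod_{\{y,y'\}\in G}\big(e^{\tau\beta\kk(y-y')}-1\big),
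\]
where $G$ runs over the graphs on $Y$ without isolated vertices. By \eqref{square} and \eqref{frac}, the expectation in the proposition is at most $\exp(\frac\beta2\la\sigma,\sigma\ra+\beta e(\sigma))\,\mathcal S$, where
\[
\mathcal S:=\sum_{l\ge0}\frac1{l!}\int_{A^l}\Psi(Y)\,e^{-\beta\K(Y)+W(Y)+C\beta l}\,d\mu^{\otimes l}(Y).
\]
It remains to show that $\log\mathcal S\le C_\tau\beta|A|$.

Suppose that $\beta\ge1$. We have $\Psi\le e^{\tau\beta\K}$ and $W(Y)\le\sum_{y\in Y}w(y)+C_0\beta l$. For any constant $C'$, \eqref{count} gives $(1-\tau)\K(Y)\ge C'l-C_{\tau,C'}|A|$. Taking $C'$ large and using \eqref{wprop}, we obtain $\mathcal S\le e^{C_\tau\beta|A|}\sum_l|A|^l/l!$, as required.

Suppose that $\beta\le1$. Join the pairs of $Y$ independently, with probabilities $1-e^{-\tau\beta\kk}\le\beta\kk$. Then $\Psi e^{-\tau\beta\K}$ is the probability that no vertex is isolated. In that event, a minimal set of edges covering all the vertices is a disjoint union of stars. Hence $\Psi e^{-\beta\K}$ is at most the sum of $\prod_{\rm edges}\beta\kk$ over the partitions of $Y$ into stars, each with a marked center and at least one leaf. For a nonzero term, every star has diameter at most $1$. Ordering $Y$ star by star, with each center before its leaves, gives $W(Y)\le\sum_{\rm centers}w+C\beta l$. The exponential formula and \eqref{wprop} then yield
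\[
\log\mathcal S\le C\int_Ae^{w}\big(e^{C\beta\,\kk*\mu}-1\big)\,d\mu\le C\beta|A|.\qedhere
\]
\end{proof}

\section{The field below the Debye length}\label{sec5}

Fix a smooth radial probability density $\psi$ supported in $B(0,1)$, and let $\psi_t=t^{-d}\psi(\cdot/t)$. In this section $0<r\le a\le\frac18$ and $0<\ep\le1$ are parameters on which the constants may depend. The smoothed field is
\[
E:=\nabla(\psi_a*\eta*u).
\]
Let $I$ be a finite subset of a translate of $\ep\Z^d$. For $\xi\in(\R^d)^I$, write $\xi\cdot E:=\sum_{j\in I}\xi_j\cdot E(j)$, and let $|\xi|$ and $|\xi|_1$ be the $\ell^2$ and $\ell^1$ norms. Then
\begin{equation}\label{sigma}
\sqrt\beta\,\xi\cdot E=\beta\int(\eta*u)\,\sigma,\qquad\sigma=-\beta^{-1/2}\dv\Xi,\qquad\Xi=\sum_{j\in I}\xi_j\psi_a(\cdot-j).
\end{equation}
Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
\la\dv\Xi,\dv\Xi\ra\le\cd\|\Xi\|_{L^2}^2\le\cd\,\Theta\,|\xi|^2,\qquad\Theta:=\sup_x\sum_{j\in\ep\Z^d}\psi_a(x-j).
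\]
Proposition~\ref{gauss}, with one piece $\sigma_j$ for each $j\in I$, therefore implies
\begin{equation}\label{shift}
\log\E e^{\sqrt\beta\,\xi\cdot E+\tau\beta\K(X\cap A)}\le\Big(\frac{\cd\Theta}2+C_{a,\ep}r^2\Big)|\xi|^2+C\sqrt\beta\,|\xi|_1+C_\tau\beta|A|,
\end{equation}
where $C_{a,\ep}$ does not depend on $r$. Take $I=\{x\}$, $|\xi|=\sqrt\beta$ and $A=\varnothing$. By Jensen's inequality,
\begin{equation}\label{mean}
|\E E(x)|\le C\qquad\text{for all }x\in\R^d .
\end{equation}

\subsection{The variance at one point}
Let $1\le\ell\le\lambda$. The part of the $i$th component of the field which comes from scales below $\ell$ is a linear statistic:
\[
E_i(x)-\psi_\ell*E_i(x)=\Fl(H_{x,i}),\qquad H_{x,i}:=\big(\partial_i(\g-\g*\psi_\ell)*\psi_a*\eta\big)(x-\cdot).
\]
By \eqref{newton} and \eqref{H},
\begin{equation}\label{Hbound}
|H_{x,i}(y)|\le C(1+|x-y|)^{1-d}\1_{|x-y|\le2\ell},\qquad\int H_{x,i}^2\,d\mu\le C\chi .
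\end{equation}

\begin{lem}\label{variance}
Let $H=H_{x,i}$. For $|t|\le c$,
\begin{equation}\label{laplace}
\big|\log\E e^{t\Fl(H)}-\mathcal M(tH)\big|\le C|t| .
\end{equation}
In particular, $\E\Fl(H)^2\le C\chi$.
\end{lem}

\begin{proof}
Choose $c$ such that $|cH|\le1$. By Lemma~\ref{tilt}, each $\PP_{t'H}$ with $|t'|\le c$ is a Gibbs measure whose background satisfies \eqref{H} with constant $e^2\Lambda$. Applying \eqref{mean} to this measure gives
\[
\Big|\E_{t'H}\int H\,d(X-f_{t'H}\mu)\Big|\le C.
\]
So \eqref{laplace} follows from \eqref{interp}. Since $\mathcal M(tH)\le Ct^2\chi$, the choice $t=\pm c\chi^{-1/2}$ gives the last assertion.
\end{proof}

\subsection{Test vectors with random signs}
Let $\Phi_0(\xi):=\log\E e^{\sqrt\beta\,\xi\cdot E}$. For a vector with entries of order one and $\beta$ small, \eqref{shift} only gives $\Phi_0(\xi)\le C\#I$. Independent signs gain a factor $\beta\chi$.

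\begin{prop}\label{typical}
Let $\zeta$ be a standard Gaussian vector in $(\R^d)^I$. For every $t>0$,
\[
\EE\,\Phi_0(t\zeta)\le C_t\,\beta\chi\,\#I .
\]
\end{prop}

\begin{proof}
Let $\xi$ have independent symmetric coordinates bounded by $M\ge1$, and let $n$ be the expected number of nonzero coordinates. We shall show that
\begin{equation}\label{bounded}
\EE\,\Phi_0(\xi)\le CM^{d+2}\beta\chi\,n .
\end{equation}
This suffices. Indeed, write $t\zeta=\sum_{m\ge1}2^{-m}\xi^m$, where $\xi^m=2^mt\zeta\1_{m-1\le|\zeta|<m}$ coordinatewise. For $\xi^m$ we can take $M=1+tm2^m$, and we have $n\le Ce^{-(m-1)^2/2}\#I$. Since $\Phi_0$ is convex, the proposition follows by summing over $m$.

To prove \eqref{bounded}, set $\ell=c_1\lambda/M$, where $c_1\in(0,1)$ is a small constant. If $\ell<1$, then $1\le\beta\lambda^2\le C\beta M^2$. In this case \eqref{shift} gives $\EE\,\Phi_0(\xi)\le C(M^2+\beta)n\le CM^4\beta n$.

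Assume now that $\ell\ge1$, so that $\beta=\lambda^{-2}$. Define $\Phi_{\rm far}$ and $\Phi_{\rm near}$ like $\Phi_0$, with $E$ replaced by $2\psi_\ell*E$ and $2(E-\psi_\ell*E)$ respectively. By the Cauchy--Schwarz inequality, $2\Phi_0\le\Phi_{\rm far}+\Phi_{\rm near}$.

\smallskip\noindent\textbf{Step 1: scales above $\ell$.}
We use \eqref{sigma} with $\psi_a$ replaced by $2\psi_\ell*\psi_a$, and Proposition~\ref{gauss} with $L=2\ell$. Since the coordinates of $\xi$ are independent and centered,
\[
\beta\,\EE\la\sigma,\sigma\ra\le\cd\,\EE\|\Xi\|_{L^2}^2\le CM^2\ell^{-d}n\le CM^{d+2}\beta n .
\]
Also $\bar\sigma\le C\lambda\ell^{-d-1}\sum_j|\xi_j|\1_{B(j,2\ell)}$. Thus $\|\bar\sigma\|_{L^\infty}\le CM^2$ and $\EE\|\bar\sigma\|_{L^1}\le CM^2n$. It follows that $\EE\,\Phi_{\rm far}(\xi)\le CM^{d+2}\beta\chi n$.

\smallskip\noindent\textbf{Step 2: scales below $\ell$.}
For any vector $\xi'$ with coordinates in $[-M,M]$,
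\[
\Phi_{\rm near}(\xi')=\log\E e^{\Fl(\varphi)},\qquad\varphi=2\sqrt\beta\sum_{j,i}\xi'_{j,i}H_{j,i}.
\]
By \eqref{Hbound}, $|\varphi|\le CM\ell/\lambda\le1$ if $c_1$ is small enough. Lemma~\ref{tilt} allows us to apply Lemma~\ref{variance} to $\PP_\varphi$. Hence
\[
\partial_{j,i}^2\Phi_{\rm near}(\xi')=4\beta\operatorname{Var}_{\PP_\varphi}\big(\Fl(H_{j,i})\big)\le C\beta\chi .
\]
Start from $\Phi_{\rm near}(0)=0$ and switch on the coordinates of $\xi$ one at a time. At each step the linear term in Taylor's formula has mean zero. We obtain $\EE\,\Phi_{\rm near}(\xi)\le C\beta\chi\,\EE|\xi|^2\le CM^2\beta\chi n$, which completes the proof of \eqref{bounded}.
\end{proof}

\section{The local laws: proof of Theorem \ref{th1}}\label{sec6}

\subsection{The energy}
Fix $\tau_1\in(\tau,1)$ and $p>1$ with $p^2\tau_1<1$, and let $q$ be the exponent conjugate to $p$. Write $\hat\K=\K(X\cap\hat A)$. We choose $a$, $\ep$ and $r$ in this order.

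\smallskip\noindent\textbf{Step 1: smoothing and sampling the field.}
We have
\[
\nabla u_{1/4}=E+G*(X-\mu)-\nabla\f*\mu,\qquad G:=\nabla\big(\g*\eta_0-\g*\eta_0*\psi_a*\kappa\big).
\]
The kernel $G$ is supported in $B(0,\frac12)$. Since $\nabla\g*\eta_0$ is bounded, $\|G\|_{L^2}\to0$ as $a\to0$, uniformly in $r\le a$. Decomposing $X-\mu$ into cells and using \eqref{count}, we get
\[
\int_A|G*(X-\mu)|^2\le C\|G\|_{L^2}^2\big(\hat\K+|\hat A|\big).
\]
Since $-\Delta\f=\cd(\delta_0-\eta_0)$, every cell $Q$ satisfies
\[
\|\nabla\f*(\1_Q\mu)\|_{L^2}^2\le\cd\iint_{Q\times Q}\f(x-y)\,d\mu(x)\,d\mu(y)\le C.
\]
Thus $\int_A|\nabla\f*\mu|^2\le C|\hat A|$. We can therefore fix $a$ so small that, for all $r\le a$,
\[
\tau\En(A)\le\frac{\tau_1}{2\cd}\int_{\hat A}|E|^2+\tau_1\hat\K+C|\hat A|.
\]

Next fix $\ep$, the inverse of an integer, so small that $\ep^d\Theta\le p$. This is possible by the convergence of Riemann sums. The integral of $|E|^2$ over $\hat A$ is the average of $\ep^d\sum_{j\in I}|E(j)|^2$ over the sets $I=(z+\ep\Z^d)\cap\hat A$, with $z\in[0,\ep)^d$. By Jensen's inequality, it suffices to bound, for each such $I$, the quantity
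\[
\mathcal L:=\log\E\exp\Big(\frac{c_0^2\beta}2\sum_{j\in I}|E(j)|^2+\tau_1\beta\hat\K\Big),\qquad c_0^2:=\frac{\tau_1\ep^d}\cd .
\]
With $\zeta$ a standard Gaussian vector in $(\R^d)^I$, we have
\[
\mathcal L=\log\EE\,e^{\Phi(\zeta)},\qquad\Phi(\xi):=\log\E\exp\big(c_0\sqrt\beta\,\xi\cdot E+\tau_1\beta\hat\K\big).
\]

\smallskip\noindent\textbf{Step 2: separating a shift.}
Apply H\"older's inequality, and then \eqref{shift} with $p\tau_1$ in place of $\tau$. For all $\xi'$ and $h$ this gives
\[
\Phi(\xi'+h)\le\frac1q\Phi_0(qc_0\xi')+\Big(\frac{p^2\tau_1}2+C_{a,\ep,p}\,r^2\Big)|h|^2+C\sqrt\beta\,|h|_1+C\beta|\hat A|.
\]
Fix $r\le a$ so small that the coefficient of $|h|^2$ is less than $\frac12$. Since $\#I=\ep^{-d}|\hat A|$, Young's inequality yields
\begin{equation}\label{split}
\Phi(\xi'+h)\le\frac1q\Phi_0(qc_0\xi')+\frac12|h|^2+C\beta|\hat A|.
\end{equation}

\smallskip\noindent\textbf{Step 3: conclusion.}
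Talagrand's inequality \cite{Tal} states the following. If the law of a random vector $\xi$ has relative entropy $\mathcal H$ with respect to the standard Gaussian measure, then $\xi$ can be coupled with a standard Gaussian vector $\zeta$ so that $\EE|\xi-\zeta|^2\le2\mathcal H$.

Let $\xi$ have density $e^{\Phi-\mathcal L}$ with respect to the Gaussian measure. Then $\mathcal H=\EE\,\Phi(\xi)-\mathcal L$. All these quantities are finite, because $E$ is bounded for fixed $N$ and so $\Phi$ is Lipschitz. By \eqref{split} and Proposition~\ref{typical},
\[
\mathcal L\le\EE\Big[\Phi(\xi)-\frac12|\xi-\zeta|^2\Big]\le\frac1q\EE\,\Phi_0(qc_0\zeta)+C\beta|\hat A|\le C\beta\chi|\hat A|.
\]
This proves \eqref{main}.

By \eqref{compare}, the logarithm in \eqref{ASlaw} is at most $C\beta\chi R^d$. By Jensen's inequality it is at least $-C\beta\,\E X(\Box_R)$, and $\E X(\Box_R)\le C\chi R^d$ by \eqref{count} and \eqref{main}. So \eqref{ASlaw} holds.

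\subsection{Discrepancies and linear statistics}
Let $\varphi$ be a compactly supported Borel function with $|\varphi(x)-\varphi(y)|\le1$ for $|x-y|\le1$. Suppose that $\varphi$ is constant on $B(x,1)$ for every $x$ outside a bounded Borel set $A$. Then $\varphi_1=\varphi*\psi_{1/2}$ satisfies $|\nabla\varphi_1|\le C\1_A$, and
\[
\Big|\Fl(\varphi)-\frac1\cd\int\nabla\varphi_1\cdot\nabla u_{1/4}\Big|\le X(A)+\mu(A).
\]
The Cauchy--Schwarz inequality and \eqref{count} give
\begin{equation}\label{det}
\Fl(\varphi)^2\le C|\hat A|\big(\En(A)+|\hat A|\big).
\end{equation}
Together with \eqref{main}, this proves \eqref{lin}, with $A$ the unit neighborhood of $\Box_R$. It also proves \eqref{disc1}, with $\varphi=\1_{\Box_R}$ and $A$ the unit neighborhood of $\partial\Box_R$.

For \eqref{disc2} it is enough to show that, with $\Box_{6R}$ the concentric cube,
\[
\frac{D^2}{R^{d-2}}\min\Big(1,\frac{|D|}{R^d}\Big)\le C\big(\En(\Box_{6R})+R^d\big).
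\]
This is clear if $|D|\le C_1R^{d-1}$, where $C_1$ is a large constant. Otherwise let $t=\min(R,|D|/(C_1R^{d-1}))\ge1$. Choose a $1/t$-Lipschitz function $\phi$ with values in $[0,1]$ which differs from $\1_{\Box_R}$ only within distance $t$ of $\partial\Box_R$. Take $\phi\ge\1_{\Box_R}$ if $D>0$, and $\phi\le\1_{\Box_R}$ if $D<0$. Then $|\Fl(\phi)|\ge|D|-CtR^{d-1}\ge|D|/2$. Applying \eqref{det} to $t\phi$ gives $t^2D^2\le CtR^{d-1}(\En(\Box_{6R})+R^d)$, which is the required bound.

\subsection{The minimal distance}
Let $|x-y|\le\frac14$. In the energy defining $Z_\mu(x,y)$, replace $y$ by a uniform point of $\partial B(y,\frac14)$. By \eqref{newton}, this lowers the energy on average by at least $\f(x-y)-C$. Jensen's inequality and Lemma~\ref{insert} give
\[
Z_\mu(x,y)\le e^{C\beta-\beta\f(x-y)}\sup_{|y'-x|\le1}Z_\mu(x,y')\le e^{C\beta-\beta\f(x-y)}Z_\mu(x).
\]
We also have $e^{\beta\g(\rr_i)}\le e^{\beta\g(1/4)}\big(1+\sum_{j\ne i}(e^{\beta\f(x_i-x_j)}-1)\big)$. Using \eqref{intensity}, we conclude that
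\[
\E\big[e^{\beta\g(\rr_i)}\,\big|\,x_i=x\big]\le e^{C\beta}\Big(1+\int\big(1-e^{-\beta\f(x-y)}\big)\,d\mu(y)\Big)\le e^{C\beta}(1+C\beta).
\]
This proves \eqref{mindist} and completes the proof of Theorem~\ref{th1}.\qed

\section{Optimality: proof of Theorem \ref{th2}}\label{sec7}

Constants may now depend on $m$. Since $\En(A)\ge\sum_{Q\subset A}\En(Q)$ and $|\hat A|\le C|A|$, it suffices to prove \eqref{lower} for a single cell $Q$. Let $x$ be its center.

\smallskip\noindent\textbf{Step 1: a deterministic bound.}
If $\K(X\cap Q)\le1$, then $X(Q)\le C$ by \eqref{count}. In that case only a bounded number of the spheres $\partial B(x_i,\frac14)$ meet $B(x,\frac18)$. So this ball contains a ball of radius $c$ which meets none of them. There $\Delta u_{1/4}=\cd\mu\ge\cd m$, and testing against a bump function gives $\int_Q|\nabla u_{1/4}|^2\ge c$. Thus $\En(Q)\ge c$ for every configuration. This proves \eqref{lower} unless $d=2$ and $\beta$ is small.

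\smallskip\noindent\textbf{Step 2: the logarithm in the plane.}
Let $d=2$ and let $\beta$ be small. We use Section~\ref{sec5} with $a=r=\frac18$, $\ell=\lambda$ and $H=H_{x,1}$. For $|y-x|\ge1$ we have $H(y)=\partial_1\g(x-y)+O(1/\lambda)$. Hence $\int H^2\,d\mu\ge c\chi$.

Let $\tilde H=H-\bar c\,\1_{B(x,\lambda)}$, where $\bar c=O(1/\lambda)$ is chosen so that $\int\tilde H\,d\mu=0$. Both $\int H\tilde H\,d\mu$ and $\int\tilde H^2\,d\mu$ equal $\int H^2\,d\mu+O(1)$. The measure $|\tilde H|\mu$ is supported in $B(x,2\lambda)$. It gives a ball of radius $t$ mass at most $Ct$ if $t\ge1$, and at most $Ct^s$ if $t\le1$. By neutrality we may replace $\g$ by $\log(4\lambda/|\cdot|)$ in $\la\tilde H\mu,\tilde H\mu\ra$, and we find that this energy is at most $C\lambda^2=C/\beta$.

Now test \eqref{defM} with $f=1+t\tilde H$, and use $f\log f\le(f-1)+\frac34(f-1)^2$ for $f\ge\frac23$. Together with Lemma~\ref{tilt}, this gives
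\[
ct^2\chi\le\mathcal M(tH)\le Ct^2\chi\qquad\text{for }|t|\le c .
\]
By \eqref{laplace}, the variable $U=\chi^{-1/2}\Fl(H)$ satisfies $\E e^U\ge1+c$ and $\E e^{2|U|}\le C$. Therefore $c\le\E|U|e^{|U|}\le C(\E U^2)^{1/2}$, that is, $\E\Fl(H)^2\ge c\chi$.

On the other hand, Proposition~\ref{gauss} with $\sigma=\mp\beta^{-1}\partial_1(\psi_\lambda*\psi_a)(\cdot-x)$ gives $\E e^{\pm\psi_\lambda*E_1(x)}\le C$. It follows that $\E E_1(x)^2\ge c\chi$. Finally, $E=\psi_a*\kappa*\nabla(u_{1/4}+\f*\mu)$ implies $|E(x)|^2\le C\En(Q)+C$. This proves \eqref{lower}.

\smallskip\noindent\textbf{Step 3: exponents larger than one.}
Consider the configurations with all $N$ points in $B(x,\delta)$, for small $\delta$. Since $\kk\ge\g-\g(\frac14)$, they contribute at least
\[
c'\,\delta^{dN}\exp\Big((\tau-1)\beta\tbinom N2\g(2\delta)\Big)
\]
to $\E e^{\tau\beta\En(A)}$, where $c'>0$ does not depend on $\delta$. If $(\tau-1)\beta(N-1)>4$, this tends to infinity as $\delta\to0$. This step does not use that $\mu$ has compact support.\qed

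\appendix
\section{Comparison of the two local energies}\label{app}

We prove \eqref{compare}. Let $\Omega=\Box_R$. Call $x_i$ \emph{interior} if it lies in $\Omega$ at distance at least $\frac12$ from $\partial\Omega$. For interior points set $\tilde\rr_i=\frac14\min(1,\min_{j\ne i,\,x_j\in\Omega}|x_i-x_j|)$, and for the others set $\tilde\rr_i=\frac14$. Let $\alpha_i$ and $\alpha_i'$ be the uniform probability measures on the spheres of center $x_i$ and radii $\tilde\rr_i$ and $\frac14$. With $\tilde u=\g*(\sum_i\alpha_i-\mu)$, the local energy of \cite[Section 2.3]{AS} is
\[
\F^\Omega=\frac1{2\cd}\int_\Omega|\nabla\tilde u|^2-\sum_{x_i\in\Omega}\Big(\tfrac12\g(\tilde\rr_i)+\la\delta_{x_i}-\alpha_i,\mu\ra\Big).
\]
The function $\tilde u-u_{1/4}$ is compactly supported in the interior of $\Omega$. Integrating by parts,
\[
\frac1\cd\int_\Omega\big(|\nabla\tilde u|^2-|\nabla u_{1/4}|^2\big)=\sum_{i,j}\big(\la\alpha_i,\alpha_j\ra-\la\alpha_i',\alpha_j'\ra\big)-2\sum_i\la\alpha_i-\alpha_i',\mu\ra .
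\]
The diagonal terms equal $\g(\tilde\rr_i)-\g(\frac14)$. By Newton's theorem, an off-diagonal term lies between $0$ and $\kk(x_i-x_j)$. It vanishes unless one of the two points is interior and $|x_i-x_j|<\frac12$, in which case both points lie in $\Omega$. Hence, for some $\vartheta\in[0,1]$,
\[
\F^\Omega=\frac1{2\cd}\int_\Omega|\nabla u_{1/4}|^2+\vartheta\,\K(X\cap\Omega)-\sum_{x_i\in\Omega}\Big(\tfrac12\g(\tfrac14)+\f*\mu(x_i)\Big).
\]
Each term of the last sum lies in $[0,C]$, and \eqref{compare} follows.

\end{document}
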